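# Superconducting strings and walls follow the Witten–Carter equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the elastic-string dynamics of superconducting cosmic strings from Witten's field theory, in which a gauged vortex carries a complex condensate. The condensate may be neutral or coupled to a prescribed electromagnetic field. Every smooth closed embedded solution of the effective equations whose current stays in the stable range is followed by exact solutions of the field equations. This holds on any compact time interval of its existence, to all orders in the thickness, and without symmetry. The same theorem holds for superconducting walls in every dimension, and justifies in the stable range the formal asymptotics proposed by Thompson. The stability condition is sharp except for the threshold case. We verify the spectral hypotheses for the quartic potential on ranges of couplings that allow timelike, null and spacelike currents.

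## 1. Introduction

Let $\mathbb R^{1+n}$ carry the metric $\eta=\operatorname{diag}(-1,1,\dots,1)$, and write $\langle a,b\rangle=\operatorname{Re}\bar ab$. For fields $u=(\phi,\sigma,A)$ consider the Lagrangian
$$
\tfrac12\langle D^\nu\phi,D_\nu\phi\rangle+\tfrac14F^{\nu\rho}F_{\nu\rho}+\tfrac12\langle\nabla^\nu\sigma,\nabla_\nu\sigma\rangle+V,
$$
$$
V=\tfrac{\lambda_\phi}4(|\phi|^2-1)^2+\tfrac12(\beta|\phi|^2-\alpha)|\sigma|^2+\tfrac{\lambda_\sigma}4|\sigma|^4 .
$$
Here $D=\varepsilon\partial-iA$, $F=\varepsilon\,dA$ and $\nabla=\varepsilon\partial-i\mathcal A$. The external potential $\mathcal A$ is a fixed one-form, bounded with all its derivatives, and may be zero. We assume $\lambda_\phi,\lambda_\sigma,\beta>0$ and $\alpha<\beta$. The field $\sigma$ is complex. We treat defects of codimension $m$ in two cases.

* **Strings:** $m=2$, $n=3$, $\phi$ is complex and $A$ is a dynamical one-form.
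* **Walls:** $m=1$, $n\ge2$ and $\phi$ is real. Everything below that refers to $A$ or to its gauge symmetry is deleted.

The field equations are
$$
\mathcal E(u):=\big(-D^\nu D_\nu\phi+V_\phi,\ \ -\nabla^\nu\nabla_\nu\sigma+V_\sigma,\ \ -\varepsilon\partial^\rho F_{\rho\nu}-\langle i\phi,D_\nu\phi\rangle\big)=0. \tag{1.1}
$$

Witten [W] observed that $\sigma$ can condense in the core of the defect and carry a current. In the theory developed by Carter, Peter and others [C, P], a thin defect then moves as a relativistic elastic body, with an equation of state determined by its cross-section. This description underlies the study of the spinning loops called vortons [DS].

### Previous results

For defects without current the limiting motion is by timelike minimal surfaces.

* Jerrard [J] proved this for the scalar and the ungauged Ginzburg–Landau wave equations.
* Del Pino, Jerrard and Musso [dPJM] obtained expansions to all orders for scalar walls.
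* Czubak and Jerrard [CJ] treated abelian Higgs strings by an energy method, for couplings at which a conjecture of Jaffe and Taubes is known.
* In a related regime, Geevechi and Jerrard [GJ] constructed slowly varying multi-vortex solutions at critical coupling.

For defects with current, Thompson [T] formally derived the effective equations for walls. He justified them for equivariant circles in $\mathbb R^{1+2}$ starting from rest, for a short time, under a nondegeneracy hypothesis that he left unverified. Salgado's thesis [Sa] studies the wall model further and concerns approximate solutions. I know it only from part of its abstract, and I claim no priority for the wall case of Sections 3, 4 and 7. To my knowledge, exact solutions following the effective dynamics had not been constructed for current-carrying walls without symmetry, or for superconducting strings at all.

### What is new

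Theorem 1 constructs such solutions in both cases. As in [dPJM], we combine a high-order approximation with a linear estimate that loses only powers of $\varepsilon$. The current creates two obstacles to that estimate. The cross-section now changes at order one along the defect. Also, the phase $e^{i\theta/\varepsilon}$ couples the zero modes to the massive modes at leading order. We overcome these with a reflection symmetry of the expansion, and with an energy built from a subsonic vector field that does not differentiate the zero modes.

We do not treat the electromagnetic field generated by the current itself, singularities or self-intersections of the defect, or the moment at which the condensate is quenched.

## 2. Statement of results

Infinitesimal gauge transformations and their adjoint are
$$
G_u\chi=(i\chi\phi,0,\varepsilon\,d\chi),\qquad G_u^*v=\langle i\phi,v_\phi\rangle-\varepsilon\partial^\nu v_{A,\nu}.
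$$
For every $u$ they satisfy
$$
G_u^*\mathcal E(u)=0,\qquad G_u^*G_u=-\varepsilon^2\Box+|\phi|^2,\qquad \Box=\partial^\nu\partial_\nu. \tag{2.1}
$$

### Profiles

For fields of $z\in\mathbb R^m$, with $\varepsilon=1$, set
$$
W_\zeta(u)=\int_{\mathbb R^m}\tfrac12|D\phi|^2+\tfrac12F_{12}^2+\tfrac12|\partial\sigma|^2+V+\tfrac\zeta2|\sigma|^2 .
$$
Identify $\mathbb R^2$ with $\mathbb C$. A *profile* is a critical point
$$
Q_\zeta=(\phi_\zeta,s_\zeta,A_\zeta)=\big(f\,z/|z|,\ s,\ a\,d\arg z\big), \tag{2.2}
$$
with $f,s,a$ real and radial and $s>0$.

Let $G_0\chi=(i\chi\phi_\zeta,0,d\chi)$. The gauge-fixed Hessian is $L_\zeta=W_\zeta''(Q_\zeta)+G_0G_0^*$, as in [St, GS]. It annihilates the phase mode and the translation modes
$$
Z_0=(0,is,0),\qquad Z_j=(D_j\phi_\zeta,\ \partial_js,\ F_{jl}\,dz^l),\quad 1\le j\le m .
$$

An open interval $\mathcal I\subset(\alpha-\beta,\infty)$ is a **regular branch** if it carries profiles, smooth in $(\zeta,z)$, with two properties:

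* $1-f$, $1-a$, $s$ and all their derivatives in $(\zeta,z)$ decay faster than any power of $|z|$, locally uniformly in $\zeta$;
* $L_\zeta\ge0$ and $\ker L_\zeta=\operatorname{span}(Z_0,\dots,Z_m)$.

The essential spectrum of $L_\zeta$ is bounded below by $\min(2\lambda_\phi,1,\beta-\alpha+\zeta)>0$, so $0$ is an isolated eigenvalue. Let $\Pi$ be the orthogonal projection onto the kernel. The equation of state is $\mu(\zeta)=W_\zeta(Q_\zeta)$.

### Stable currents

For functions of $z$, the symbols $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ also denote the norm and inner product of $L^2(\mathbb R^m)$. Let $Jv=(0,iv_\sigma,0)$. For $v(\xi,z)$ with $\xi\in\mathbb R$ and $v'=\partial_\xi v$, set
$$
\mathcal Q_{\zeta,\kappa}(v)=\int_{\mathbb R}\|v'\|^2+2\kappa\langle Jv,v'\rangle+\langle L_\zeta v,v\rangle\,d\xi .
$$
This is the second variation at a straight defect whose phase has wavenumber $\kappa$. Let $\kappa_*(\zeta)$ be the supremum of those $\kappa\ge0$ for which there is $C$ such that
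$$
\int\|v'\|^2+\|(1-\Pi)v\|_{H^1}^2\,d\xi\le C\,\mathcal Q_{\zeta,\kappa}(v)\quad\text{for all }v\in H^1(\mathbb R^{1+m}). \tag{2.3}
$$
We call $\zeta\in\mathcal I$ **stable** if $\zeta<\kappa_*(\zeta)^2$. Section 3 shows that the stable set is open and contains every $\zeta\le0$ in $\mathcal I$. It also shows that perturbations grow exponentially at a rate of order $1/\varepsilon$ when $\zeta>\kappa_*(\zeta)^2$.

### The effective equations

Let $I\supset[0,T]$ be an open interval. A *worldsheet* is a pair $(\Gamma,\theta)$ of the following kind.

* $\Gamma=\Psi^{-1}(0)$ is timelike, where $\Psi:I\times\mathbb R^n\to\mathbb R^m$ is smooth, has $0$ as a regular value, and equals $1$ outside a bounded spatial region.
* $\theta$ is a possibly multivalued function on $\Gamma$, so that $d\theta$ is a smooth closed one-form.

After shrinking $I$, every timelike motion of a closed embedded hypersurface has this form. So does every timelike motion of a knot or link in $\mathbb R^3$, by the existence of Seifert surfaces and isotopy extension.

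Let $Y(y)$ be the embedding and $\gamma$ the induced metric. Let $\mathbf n_j$ be the orthonormal normal frame for which the matrix $(d\Psi(\mathbf n_j))_j$ is symmetric and positive definite. Put $K^j_{ab}=\eta(\partial_a\partial_bY,\mathbf n_j)$ and
$$
k=d\theta-Y^*\mathcal A,\qquad \zeta=\gamma^{ab}k_ak_b,
$$
$$
\mathsf T^{ab}=\mu\gamma^{ab}-2\mu'k^ak^b,\qquad \mathsf S^{ab}=\mu'\gamma^{ab}+2\mu''k^ak^b .
$$
The **Witten–Carter equations** are the Euler–Lagrange equations of $\int_\Gamma\mu(\zeta)\,d\mathrm{vol}$:
$$
\operatorname{div}_\Gamma(\mu'k)=0,\qquad \mathsf T^{ab}K_{ab}^j+2\mu'\,d\mathcal A(\mathbf n_j,k^\sharp)=0. \tag{2.4}
$$
For walls with $\mathcal A=0$ these are the equations proposed in [T].

Fermi coordinates $(y,x)\mapsto Y(y)+x^j\mathbf n_j(y)$ are defined in a tube $|x|<\delta_0$. The expected field there is
$$
\mathbf Q[\Gamma,\theta]=\Big(\phi_{\zeta(y)}(x/\varepsilon),\ \ e^{i\Theta/\varepsilon}s_{\zeta(y)}(x/\varepsilon),\ \ A_{\zeta(y),j}(x/\varepsilon)\,dx^j\Big),
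$$
where $\Theta=\theta(y)+x^j\mathcal A_{Y(y)}(\mathbf n_j)$.

On time slices we use the norms
$$
\|v\|_r=\sum_{l\le r}\|(\varepsilon\partial_{\rm space})^lv\|_{L^2(\mathbb R^n)},\qquad [v]_r=\|v\|_{r+1}+\|\varepsilon\partial_tv\|_r .
$$
Cauchy data are *admissible* if they satisfy the Gauss constraint $\mathcal E(u)_{A_0}=0$. The initial value of $\partial_tA_0$ is a gauge choice, which we are free to reset.

**Theorem 1.** *Let $(\Gamma,\theta)$ solve (2.4), with $\zeta$ taking stable values in a regular branch. Fix integers $r>n/2$ and $N\ge5r+4$. For all small $\varepsilon$ there are a worldsheet $(\Gamma_\varepsilon,\theta_\varepsilon)$, with $e^{i\theta_\varepsilon/\varepsilon}$ single-valued, and a smooth field $U_\varepsilon$ on $[0,T]\times\mathbb R^n$, such that the following hold.*

1. *$(\Gamma_\varepsilon,d\theta_\varepsilon)=(\Gamma,d\theta)+O(\varepsilon)$ in every $C^l$. If $e^{i\theta/\varepsilon}$ is single-valued, then $(\Gamma_\varepsilon,\theta_\varepsilon)=(\Gamma,\theta)+O(\varepsilon^2)$.*
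2. *$U_\varepsilon=\mathbf Q[\Gamma_\varepsilon,\theta_\varepsilon]+O(\varepsilon)$ uniformly in a tube of fixed radius. Outside the tube it is a vacuum: $|\phi|=1$, $D\phi=0$, $\sigma=0$.*
3. *There are admissible data, differing from those of $U_\varepsilon$ by $H^\infty$ functions, with $[u-U_\varepsilon]_r(0)\le\varepsilon^N$. All such data generate smooth solutions $u$ of (1.1) on $[0,T]\times\mathbb R^n$ which, in a suitable gauge, satisfy*
$$
\sup_{[0,T]}\,[u-U_\varepsilon]_r\le C\varepsilon^{N-2r-2}.
$$

*In particular $u=\mathbf Q[\Gamma_\varepsilon,\theta_\varepsilon]+O(\varepsilon)$ uniformly in the tube. If $e^{i\theta/\varepsilon}$ is single-valued, then also $u=\mathbf Q[\Gamma,\theta]+O(\varepsilon)$.*

The next theorem verifies the hypotheses. Let $f_0$ be the modulus of the kink, or of the degree-one vortex of [GS], with $\sigma=0$. Let $e_0<e_1\le\beta$ be the first two min–max values of $-\Delta+\beta f_0^2$ on $\mathbb R^m$. The first is a simple eigenvalue because attractive potentials bind in dimensions one and two. Set $\mathcal I_0=(\alpha-\beta,\alpha-e_0)$.

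**Theorem 2.**

*(a) For walls, $\mathcal I_0$ is a regular branch whenever $\beta^2<\lambda_\phi\lambda_\sigma$.*

*(b) For strings, fix $\lambda_\phi,\beta,\alpha$ and an open interval $\mathcal I\Subset\mathcal I_0$. For all large $\lambda_\sigma$, $\mathcal I$ is a regular branch. If also $\alpha<(3e_0+e_1)/4$, then for all large $\lambda_\sigma$ a value $\zeta\in\mathcal I$ is stable exactly when $\mu'+2\zeta\mu''>0$, that is, exactly when the phase equation in (2.4) is hyperbolic.*

If $e_0<\alpha<\beta$, then $0\in\mathcal I_0$. Theorem 1 then allows currents that change between timelike, null and spacelike. Thompson's potential is the case $\alpha=\lambda_\sigma$. For example, $(\lambda_\phi,\lambda_\sigma,\beta)=(2,\frac58,\frac34)$ satisfies (a), with $e_0=\frac12$ and $\mathcal I_0=(-\frac18,\frac18)$.

**Long-lived vortons.** Let $\mathcal A=0$ and let $\zeta$ be stable. Put $\kappa^2=\mu/(2\mu')$ and $\omega^2=\kappa^2-\zeta$, which is positive by Lemma 3.1. A static circle with arclength $\xi$ and phase $\theta=\kappa\xi-\omega t$ solves (2.4), since $\mathsf T^{\xi\xi}=0$. Hence, for every $T$ and all small $\varepsilon$, the field theory has a solution that stays close to this ring throughout $[0,T]$.

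**Strings without current.** Delete $\sigma$, $\theta$ and $Z_0$ from the proof of Theorem 1. Then $\mu$ is constant, $J=0$, and the spectral hypothesis is the theorem of [GS] quoted in Section 7. This gives Nambu–Goto dynamics for degree-one abelian Higgs strings, to all orders and for every $\lambda_\phi>0$.

## 3. The stability condition

Write $v=p+(0,ib,0)$ with $b$ and $p_\sigma$ real. Then $L_\zeta=L_+\oplus L_-$, where
$$
L_-=-\Delta+\beta f^2-\alpha+\zeta+\lambda_\sigma s^2,\qquad L_-s=0 .
$$
Let $\ell>0$ be the bottom of the spectrum of $L_-$ on $s^\perp$.

Since $G_0^*\partial_\zeta Q=0$, differentiating the profile equation gives $L_+\partial_\zeta Q=-(0,s,0)$. Therefore
$$
\mu'=\tfrac12\|s\|^2>0,\qquad \mu''=\langle s,\partial_\zeta s\rangle=-\langle L_+\partial_\zeta Q,\partial_\zeta Q\rangle<0. \tag{3.1}
$$
Stationarity of $W_\zeta$ in the direction $z_1Z_1$, which stretches the $z_1$ axis, gives $\|Z_1\|^2=\mu$.

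**Lemma 3.1.**

*(a) The set of $(\zeta,\kappa)$ satisfying (2.3) is open in $\mathcal I\times[0,\infty)$, and $C$ is locally uniform on it. This set is $\{0\le\kappa<\kappa_*(\zeta)\}$, and $\kappa_*>0$.*

*(b) If (2.3) holds, then $\mu-2\kappa^2\mu'>0$ and $\mu'+2\kappa^2\mu''>0$.*

*(c) If $\mu'+2\kappa^2\mu''>0$ and $4\kappa^2<\ell$, then (2.3) holds.*

*Proof.* (a) The spectral gap gives (2.3) for $\kappa=0$. The form is affine in $\kappa$, so the admissible $\kappa$ form an interval.

Since $s$ is real and $\int s\,\partial_js=0$, we have $\Pi J\Pi=0$. With $w=(1-\Pi)v$, integration by parts gives
$$
\mathcal Q_{\zeta,\kappa}(v)=\int\|v'\|^2+2\kappa\langle Jw,\,2\Pi v'+w'\rangle+\langle L_\zeta w,w\rangle . \tag{3.2}
$$
This form is bounded in the norm on the left of (2.3). Identify the kernels for nearby $\zeta$ by a continuous family of unitaries that differ from the identity by finite-rank operators with Schwartz kernels. Then (3.2) depends continuously on $(\zeta,\kappa)$ in that norm, so coercivity is an open condition.

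(b) The cross term of $\mathcal Q$ is $4\kappa\int\langle p_\sigma,b'\rangle$. For $c\in C_c^\infty(\mathbb R)$, use (3.1) and $L_-(z_1s)=-2\partial_1s$ to compute
$$
\mathcal Q\big(cZ_0+2\kappa c'\partial_\zeta Q\big)=2(\mu'+2\kappa^2\mu'')\int c'^2+O\Big(\int c''^2\Big),
$$
$$
\mathcal Q\big(cZ_1-\kappa c'(0,iz_1s,0)\big)=(\mu-2\kappa^2\mu')\int c'^2+O\Big(\int c''^2\Big).
$$
Dilate $c$ so that $\int c''^2/\int c'^2\to0$, and apply (2.3).

(c) Write $b=b_0s+b_\perp$ with $b_\perp\perp s$. The cross term becomes
$$
4\kappa\int b_0'\langle p_\sigma,s\rangle-4\kappa\int\langle p_\sigma',b_\perp\rangle .
$$
By (3.1) and Cauchy–Schwarz, $\langle p_\sigma,s\rangle^2\le|\mu''|\langle L_+p,p\rangle$. So the cross term is bounded in absolute value by
$$
\kappa\sqrt{2|\mu''|/\mu'}\int\big(\|b_0's\|^2+\langle L_+p,p\rangle\big)+\frac{2\kappa}{\sqrt\ell}\int\big(\|p'\|^2+\langle L_-b,b\rangle\big).
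$$
Both coefficients are less than one. Hence $\mathcal Q_{\zeta,\kappa}\ge C^{-1}\mathcal Q_{\zeta,0}$. ∎

For a timelike vector $X$ tangent to $\Gamma$, put $|X|=\sqrt{-\gamma(X,X)}$. Let $\kappa_X$ be the length of the component of $k$ orthogonal to $X$, so that
$$
\kappa_X^2=\zeta+k(X)^2/|X|^2 .
$$

**Lemma 3.2.** *If $\zeta$ is everywhere stable, then $\Gamma$ has a smooth future timelike vector field $X$ with $\kappa_X<\kappa_*(\zeta)$.*

*Proof.* At each point $\inf_X\kappa_X^2=\max(\zeta,0)<\kappa_*^2$, so admissible vectors exist. They extend to admissible local fields by Lemma 3.1(a). The condition reads $|k(X)|<(\kappa_*^2-\zeta)^{1/2}|X|$. It defines a convex cone, because $|X|$ is concave on the future cone. A partition of unity finishes the proof. ∎

Normalize $X$ by $dt(X)=1$. Its flow gives coordinates $y=(y^0,\xi)\in I\times\Sigma$ on $\Gamma$, with $\Sigma$ compact, $y^0=t$ and $X=\partial_0$. Indices $p,q$ will refer to $\xi$. The matrix $(\gamma^{pq})$ is positive definite, and $(k^p)$ has length $\kappa_X$ with respect to its inverse. By (3.1) and Lemma 3.1(b),
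$$
\mathsf T^{00}<0,\quad \mathsf S^{00}<0,\quad (\mathsf T^{pq})>0,\quad(\mathsf S^{pq})>0. \tag{3.3}
$$

Vary $Y$ by $h=h^j\mathbf n_j$ and $\theta$ by $\dot\theta$, and put $h^0=\dot\theta-\mathcal A(h)$. Then
$$
\dot\gamma_{ab}=-2h^jK^j_{ab},\qquad \dot k=dh^0-d\mathcal A(h,\cdot). \tag{3.4}
$$
The linearization of (2.4) therefore has the diagonal principal part $(\mathsf S^{ab}\partial_a\partial_bh^0,\ \mathsf T^{ab}\partial_a\partial_bh^j)$. By (3.3) it is a system of wave equations coupled only through lower-order terms. Its Cauchy problem with smooth sources has smooth solutions on all of $I\times\Sigma$.

The same computation shows that (2.4) has local solutions for arbitrary smooth Cauchy data with stable $\zeta$. Write the unknown as a normal graph over any worldsheet with those data. The principal coefficient matrices are symmetric, because the system is variational, and they have the signs (3.3) near the data. Standard theory for such systems [HKM] applies.

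**Proposition 3.3 (sharpness).** *Let $\mathcal A=0$ and $\zeta>\kappa_*(\zeta)^2$. The linearization of (1.1) at the flat defect with $\theta=\sqrt\zeta\,\xi$ has solutions growing like $e^{\omega t/\varepsilon}$, with $\omega>0$ independent of $\varepsilon$.*

*Proof.* Put $\kappa=\sqrt\zeta$. If $\mathcal Q_{\zeta,\kappa}\ge0$, interpolation with $\mathcal Q_{\zeta,0}$ would give $\kappa_*\ge\kappa$. So the form takes a negative value. By Fourier transform in $\xi$, the complexified operator $L_\zeta+\tau^2-2\sqrt{-1}\,\kappa\tau J$ has negative spectrum for some $\tau\in\mathbb R$.

Its essential spectrum is positive, because its $\sigma$ block at infinity is $-\Delta+(\tau\pm\kappa)^2+\beta-\alpha$. So it has an eigenvalue $-\omega^2<0$. Multiplying the eigenfunction by $e^{(\omega t+\sqrt{-1}\tau\xi)/\varepsilon}$ gives a solution of $(\mathcal E'+GG^*)v=0$. By (2.1), $(\omega^2+\tau^2-\Delta+f^2)G^*v=0$. Hence $G^*v=0$ and $\mathcal E'v=0$. ∎

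## 4. Approximate solutions

We work over a compact time interval containing $[0,T]$ in its interior.

### 4.1 Tube variables and a reflection

For now let $(\Gamma,\theta)$ be any worldsheet with $\zeta\in\mathcal I$. Put $z=x/\varepsilon$, remove the factor $e^{i\Theta/\varepsilon}$ from $\sigma$, and write $A=A_a\,dy^a+A_j\,dx^j$. In these *tube variables*, $\mathbf Q$ is simply $Q=Q_{\zeta(y)}(z)$, and
$$
D_a=\varepsilon\partial_a-iA_a,\quad D_j=\partial_{z_j}-iA_j,\quad \nabla_a=\varepsilon\partial_a+i\mathbf k_a,\quad \nabla_j=\partial_{z_j}+i\mathbf k_j,
$$
where $\mathbf k=d\Theta-\mathcal A$. The components of $\mathbf k$ and of the metric are smooth functions of $(y,\varepsilon z)$. At $x=0$ we have $\mathbf k=k_a\,dy^a$, and the metric is $\gamma\oplus\mathrm{Id}$.

Let $\mathscr S$ be the space of smooth functions of $y$ with values in the Schwartz functions of $z$. We write $O_{\mathscr S}(\varepsilon^l)$ for a function that is $O(\varepsilon^l(1+|z|)^{-j})$ in the tube for every $j$, together with all its $(y,z)$ derivatives.

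If $u-Q\in\mathscr S$, then $D\phi$, $F$, $\sigma$ and $1-|\phi|^2$ decay rapidly. So $\mathcal E(u)$ has a Taylor expansion in $\varepsilon$ with coefficients in $\mathscr S$. At $\varepsilon=0$ we have $\mathcal E(Q)=0$. The linearization there is $W_\zeta''(Q)$ on $(\phi,\sigma,A_j)$, and $-\Delta_z+f^2$ on each $A_a$. We extend $L=L_\zeta$ to the components $A_a$ by this last operator, which is strictly positive. Its kernel and the inequality (2.3) are unaffected.

The operator $L+\Pi$ is invertible on $L^2$. It remains so after conjugation by $(1+\tau|z|^2)^j$ for small $\tau>0$. Elliptic regularity and differentiation in $\zeta$ then show that its inverse preserves $\mathscr S$.

Define
$$
(\iota u)(y,z)=\big(-\phi(y,-z),\ \overline{\sigma(y,-z)},\ -A(y,-z)\big).
$$
The expressions in tube variables make sense for either sign of $\varepsilon$. The substitution $(\varepsilon,z)\mapsto(-\varepsilon,-z)$ fixes $x$. Combined with $A\mapsto-A$ and conjugation of $\sigma$, it reverses the sign of every covariant derivative. Hence
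$$
\mathcal E^{-\varepsilon}(\iota u)=\iota\,\mathcal E^{\varepsilon}(u). \tag{4.1}
$$
The operators $G$, $G^*$ and $G_0^*$ are equivariant in the same way, with gauge functions transforming by $\chi(z)\mapsto\chi(-z)$. Directly from (2.2),
$$
\iota Q=Q,\qquad \iota Z_j=-Z_j\quad(0\le j\le m). \tag{4.2}
$$
The phase mode and the translation modes thus have the same parity. This fact drives the cancellations below.

### 4.2 Formal reduction

Write $c\cdot Z=\sum_{j=0}^mc_jZ_j$. We solve
$$
\mathcal E(u)+G_u\psi=\sum_{l\ge1}\varepsilon^l\Lambda_l(y)\cdot Z,\qquad \psi=G_0^*(u-Q), \tag{4.3}
$$
by a formal series $u=Q+\sum_{l\ge1}\varepsilon^lu_l$, with $u_l\in\mathscr S$ and $\Pi u_l=0$.

At order $l$ the equation reads $Lu_l+r_l=\Lambda_l\cdot Z$, where $r_l\in\mathscr S$ is determined by the earlier terms. Its unique solution is
$$
\Lambda_l\cdot Z=\Pi r_l,\qquad u_l=-L^{-1}(1-\Pi)r_l .
$$
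At each $y$, these depend smoothly on finitely many derivatives of $Y$, $\mathbf n_j$ and $d\theta$. Uniqueness, (4.1) and (4.2) give
$$
\iota u_l=(-1)^lu_l,\qquad \Lambda_l=0\ \text{ for even }l. \tag{4.4}
$$

**Lemma 4.1.** *The vector $\Lambda_1$ is an invertible matrix times the left sides of (2.4).*

*Proof.* We have $\mathcal E(\mathbf Q)=\varepsilon r_1+O_{\mathscr S}(\varepsilon^2)$. Vary $(Y,\theta)$ as in (3.4), with support in a coordinate patch. The action of $\mathbf Q$ over a fixed tube around the patch is
$$
\varepsilon^m\Big(\int\mu(\zeta)\,d\mathrm{vol}+O(\varepsilon)\Big),
$$
and this expansion can be differentiated in the variation parameter.

At a fixed spacetime point of $\Gamma$, the coordinate $x^j$ varies by $-h^j$ and $\Theta$ varies by $h^0$. So the variation of $\mathbf Q$ at fixed spacetime points is
$$
\varepsilon^{-1}\Big(h^0Z_0-\sum_{j\ge1}h^jZ_j\Big)+G_{\mathbf Q}\big(-\varepsilon^{-1}h^jA_{\zeta,j}\big)+O(1),
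$$
where the remainder is polynomially bounded in $z$. The gauge term does not contribute to the variation of the action, by (2.1). Comparing leading orders and using (3.4) gives
$$
\langle r_1,Z_0\rangle=-2\operatorname{div}_\Gamma(\mu'k),\qquad \langle r_1,Z_j\rangle=\mathsf T^{ab}K^j_{ab}+2\mu'\,d\mathcal A(\mathbf n_j,k^\sharp).
$$
The Gram matrix of the $Z_j$ is invertible. ∎

### 4.3 Correcting the worldsheet

Now let $(\Gamma,\theta)$ be as in Theorem 1. Fix closed one-forms dual to a basis of $H_1(\Gamma;\mathbb Z)$ modulo torsion. Let $d\theta_*$ be a combination of them with coefficients in $[0,2\pi]$, regarded for now as a parameter. Set
$$
Y_\varepsilon=Y+\sum_{l=1}^{N-1}\varepsilon^lh_l,\qquad \theta_\varepsilon=\theta+\varepsilon\theta_*+\sum_{l=1}^{N-1}\varepsilon^l\theta_l,
$$
with $h_l$ normal and $\theta_l$ single-valued. Obtain the normal frame of $Y_\varepsilon$ from $\mathbf n_j$ by projection and orthonormalization. We require
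$$
\sum_{l=1}^N\varepsilon^{l-1}\Lambda_l[Y_\varepsilon,\theta_\varepsilon]=O(\varepsilon^N). \tag{4.5}
$$

At order zero this is (2.4). At order $l\ge1$ it is the linearization of (2.4) applied to $(h_l,\theta_l)$, with a smooth source determined by $\theta_*$ and the earlier terms. By Section 3 we can solve it with zero Cauchy data. All bounds are uniform in $\theta_*$. If $\theta_*=0$, then $h_1=0$ and $\theta_1=0$, because $\Lambda_2=0$.

Let $U^{\rm in}=Q+\sum_{l\le N}\varepsilon^lu_l$, built on $(Y_\varepsilon,\theta_\varepsilon)$. By (4.3) and (4.5),
$$
\mathcal E(U^{\rm in})+G_{U^{\rm in}}\psi=O_{\mathscr S}(\varepsilon^{N+1}).
$$
Applying (2.1) gives $(-\varepsilon^2\Box+|\phi|^2)\psi=O_{\mathscr S}(\varepsilon^{N+1})$.

The function $\psi$ is smooth in $\varepsilon$ with values in $\mathscr S$. If its first nonzero Taylor coefficient had order at most $N$, that coefficient would lie in the kernel of $-\Delta_z+f^2$, which is trivial. So both $\psi$ and $\mathcal E(U^{\rm in})$ are $O_{\mathscr S}(\varepsilon^{N+1})$.

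For each $\varepsilon$, now choose $\theta_*$ so that $e^{i\theta_\varepsilon/\varepsilon}$ is single-valued. Take $\theta_*=0$ when possible.

### 4.4 Gluing to the vacuum

By the choice of frame, convex combinations of $\Psi$ and the Fermi coordinate $x$ of $\Gamma$ do not vanish in a small punctured tube. So we may assume $\Psi=x$ near $\Gamma$. Interpolate once more, across a fixed annulus, with the Fermi coordinate of $\Gamma_\varepsilon$, which differs from $x$ by $O(\varepsilon)$. After decreasing $\delta_0$, this gives uniformly smooth maps $\Psi_\varepsilon$ that equal the Fermi coordinate of $\Gamma_\varepsilon$ in its $\delta_0$-tube and are bounded away from zero outside it.

Set
$$
\phi_\infty=\Psi_\varepsilon/|\Psi_\varepsilon|,\qquad U^{\rm out}=\big(\phi_\infty,\,0,\,\varepsilon\langle i\phi_\infty,d\phi_\infty\rangle\big).
$$
This is an exact vacuum away from $\Gamma_\varepsilon$. For each fixed $\delta>0$, we have $U^{\rm in}-U^{\rm out}=O(\varepsilon^\infty)$ on $\delta\le|x|<\delta_0$, with all derivatives.

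Define $U=U_\varepsilon$ by interpolating between the two fields in $\delta_0/2<|x|<\delta_0$. Then parts 1 and 2 of Theorem 1 hold, all $(\varepsilon\partial)^lU$ are uniformly bounded, and
$$
\sup_{[0,T]}\|\mathcal E(U)\|_r\le C\varepsilon^{N+1}. \tag{4.6}
$$

## 5. The linear estimate

Let $P=\mathcal E'(U)+G_UG_U^*$. With all coefficients evaluated at $U$, direct computation gives
$$
\begin{aligned}
(Pv)_\phi&=-D^\nu D_\nu v_\phi+2iv_A^\nu D_\nu\phi+i\phi\langle i\phi,v_\phi\rangle+(V''v)_\phi,\\
(Pv)_\sigma&=-\nabla^\nu\nabla_\nu v_\sigma+(V''v)_\sigma,\\
(Pv)_{A,\nu}&=-\varepsilon^2\Box v_{A,\nu}+|\phi|^2v_{A,\nu}+2\langle iD_\nu\phi,v_\phi\rangle .
\end{aligned}\tag{5.1}
$$
The brackets in (5.1) are pointwise.

**Proposition 5.1.** *For each integer $r\ge0$, all small $\varepsilon$, all $T'\le T$ and all $v\in C^\infty([0,T'];H^\infty)$,*
$$
\sup_{[0,T']}[v]_r\le C_r\,\varepsilon^{-2r-2}\Big([v]_r(0)+\int_0^{T'}\|Pv\|_r\,dt\Big).
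$$

Throughout the proof, the geometry is that of $(\Gamma_\varepsilon,\theta_\varepsilon)$. We regard it as a parameter in a bounded subset of $C^\infty$, and hold it fixed when expanding in $\varepsilon$. The field $X$ of Lemma 3.2, transported to $\Gamma_\varepsilon$, is uniformly admissible by Lemma 3.1(a). We use the associated coordinates $(y^0,\xi)$.

### Step 1. The operator near the defect

Let $\delta<\delta_0/2$ be small; it is fixed in Step 4. On $|x|<\delta$, replace $y^0$ by the laboratory time $t=y^0+O(|x|)$, keeping $\xi$ and $x$. We continue to represent $v$ by the components of Section 4.1, with their Euclidean inner product.

Let $g^{\nu\rho}$ be the inverse metric in the coordinates $(t,\xi,x)$. The indices $a,b$ now refer to $(t,\xi)$. Note that $g^{00}=-1$. Second derivatives and integrals on $\Sigma$ are taken with respect to a fixed Riemannian metric.

We claim that
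$$
P=-\varepsilon^2g^{ab}\partial_a\partial_b-2\varepsilon B^a\partial_a+H+\varepsilon R+\varepsilon^2R^a\partial_a, \tag{5.2}
$$
where the coefficients are operators in $z$ with the following properties.

* $B^a$ is skew-symmetric and $H$ is symmetric.
* $B^a,R:H^1\to L^2$, $R^a:L^2\to L^2$ and $H:H^1\to H^{-1}$ are bounded uniformly in $\varepsilon$, together with their $(t,\xi)$ derivatives.

Here all operators act on functions supported in $|z|<\delta/\varepsilon$.

To see this, let $\Omega$ be the skew-matrix-valued one-form acting as $-iA$ on $v_\phi$, as $i\mathbf k$ on $v_\sigma$, and as zero on $v_A$. The differential part of (5.1) is
$$
-g^{\nu\rho}(\varepsilon\partial_\nu+\Omega_\nu)(\varepsilon\partial_\rho+\Omega_\rho),
$$
plus Christoffel terms that belong to $\varepsilon R+\varepsilon^2R^a\partial_a$. We take
$$
B^a=\tfrac12\big(g^{aj}\partial_{z_j}+\partial_{z_j}\circ g^{aj}\big)+g^{a\nu}\Omega_\nu .
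$$
The terms containing no $\partial_a$ are symmetric modulo $\varepsilon R$.

Among the remaining terms of (5.1), only the pair containing $D\phi$ can fail to be symmetric. In Fermi coordinates $D\phi=O_{\mathscr S}(1)$, its tangential components are $O_{\mathscr S}(\varepsilon)$, and the metric is $\gamma\oplus\mathrm{Id}+O(\varepsilon|z|)$. So the failure of symmetry is $O(\varepsilon)$, and it goes into $\varepsilon R$. This proves (5.2).

On the worldsheet, $dx^j$ is orthogonal to $d\xi^p$ and to $\mathbf k$. Therefore, for $\varepsilon\le\delta$ and in the operator norms above,
$$
g^{pq}=\gamma^{pq}+O(\delta),\qquad B^p=k^pJ+O(\delta),\qquad H=L_\zeta+O(\delta). \tag{5.3}
$$
From here on $\gamma$, $k$, $\zeta$, $Z_j$ and $\Pi$ are evaluated at the point $(t,\xi)$ of the worldsheet.

### Step 2. Cancellations on the zero modes

On $\mathscr S$ we have an expansion $P=L+\varepsilon P_1+O(\varepsilon^2)$. The change from $y^0$ to $t$ involves $z$ only through $\varepsilon z$, so it respects the reflection. By (4.1) and (4.4),
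$$
\iota P_1=-P_1\iota .
$$
For any smooth $c(t,\xi)$, the field $cZ_j$ is $\iota$-odd. So $P_1(cZ_j)$ is $\iota$-even, and hence orthogonal to every $Z_l$. Thus $\langle P(cZ_j),Z_l\rangle=O(\varepsilon^2)$.

Take $c=1$, and then take $c$ to be a coordinate function. With $\Xi_j:=\varepsilon^{-1}PZ_j$, we obtain
$$
\|\Xi_j\|+\|\partial_t\Xi_j\|\le C,\qquad \|HZ_j\|+|\langle\Xi_j,Z_l\rangle|+|\langle B^aZ_j,Z_l\rangle|\le C\varepsilon. \tag{5.4}
$$

Fix a cutoff $\chi(x)$ supported in $|x|<\delta$ and equal to one on $|x|\le\delta/2$. From now on $Z_j$ stands for $\chi Z_j$. This changes (5.4) only by $O(\varepsilon^\infty)$.

### Step 3. The energy identity

Decompose
$$
\chi v=c\cdot Z+w,\qquad \Pi w=0,
$$
where $c=c(t,\xi)\in\mathbb R^{m+1}$. With $\partial=(\partial_t,\partial_\xi)$, define
$$
\mathfrak n^2=\varepsilon^2|c|^2+\varepsilon^2|\partial c|^2+\varepsilon^2\|\partial w\|^2+\|w\|_{H^1}^2,\qquad \mathcal N_{\rm in}^2=\int_\Sigma\mathfrak n^2 .
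$$
Introduce derivatives that do not act on $Z$:
$$
v_a=(\partial_ac)\cdot Z+\partial_aw .
$$
Then $\varepsilon\|v_a\|\le C\mathfrak n$ and $\varepsilon\|\partial_av_b-\partial_bv_a\|\le C\mathfrak n$. By (5.2),
$$
P(\chi v)=-\varepsilon^2g^{ab}\partial_av_b-2\varepsilon B^av_a+Hw+\varepsilon\,c\cdot\Xi+O_{L^2}(\varepsilon\mathfrak n). \tag{5.5}
$$

Pair (5.5) with $v_0$ and integrate over $\Sigma$. Write $\simeq$ for equality up to $O(\mathcal N_{\rm in}^2)$. The remainder in (5.5) contributes $\simeq0$. We treat the four other terms in turn.

*The wave term.* Exchanging $\partial_av_b$ with $\partial_bv_a$ costs $\simeq0$. The mixed terms then become $-\varepsilon^2g^{0p}\partial_p|v_0|^2$, whose integral is $\simeq0$. Integration by parts in the spatial terms gives
$$
-\varepsilon^2\int\langle g^{ab}\partial_av_b,v_0\rangle\simeq\frac d{dt}\,\frac{\varepsilon^2}2\int\|v_0\|^2+\langle g^{pq}v_p,v_q\rangle .
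$$

*The first-order term.* Skew-symmetry gives $\langle B^0v_0,v_0\rangle=0$. In $-2\varepsilon\langle B^pv_p,v_0\rangle$, the part quadratic in $c$ is $O(\varepsilon^2|\partial c|^2)$ by (5.4). After one integration by parts in $\xi$, the mixed part is
$$
-2\varepsilon\int\Big(\partial_pc\cdot\langle B^pZ,\partial_tw\rangle-\partial_tc\cdot\langle B^pZ,\partial_pw\rangle\Big)\simeq\frac d{dt}\,2\varepsilon\int\langle B^pw,\partial_pc\cdot Z\rangle .
$$
Similarly, the part quadratic in $w$ is
$$
-2\varepsilon\int\langle B^p\partial_pw,\partial_tw\rangle\simeq\frac d{dt}\,\varepsilon\int\langle B^pw,\partial_pw\rangle .
$$
In both formulas, derivatives falling on coefficients produce terms bounded by $C\varepsilon(|\partial c|+\|\partial w\|)\|w\|_{H^1}\le C\mathfrak n^2$.

*The term $Hw$.* By (5.4), $|\langle Hw,\partial_tc\cdot Z\rangle|\le C\varepsilon|\partial_tc|\,\|w\|$. Hence
$$
\int\langle Hw,v_0\rangle\simeq\frac d{dt}\,\frac12\int\langle Hw,w\rangle .
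$$

*The term $\varepsilon c\cdot\Xi$.* By (5.4), its pairing with $\partial_tc\cdot Z$ is $O(\varepsilon^2|c||\partial_tc|)$. Hence
$$
\varepsilon\int\langle c\cdot\Xi,v_0\rangle\simeq\frac d{dt}\,\varepsilon\int\langle c\cdot\Xi,w\rangle .
$$

Now set
$$
\mathcal B=\int_\Sigma\varepsilon^2\langle g^{pq}v_p,v_q\rangle+2\varepsilon\langle B^pw,\,2\partial_pc\cdot Z+\partial_pw\rangle+\langle Hw,w\rangle,
$$
$$
E_{\rm in}=\mathcal B+\int_\Sigma\varepsilon^2\|v_0\|^2+2\varepsilon\langle c\cdot\Xi,w\rangle+K\varepsilon^2|c|^2,
$$
where $K$ is a constant to be chosen. The time derivative of the last term is $\simeq0$. We have proved
$$
|E_{\rm in}'|\le C\mathcal N_{\rm in}^2+C\varepsilon^{-1}\|P(\chi v)\|_{L^2(\Sigma\times\mathbb R^m)}\,\mathcal N_{\rm in}. \tag{5.6}
$$

### Step 4. Coercivity

We show that $E_{\rm in}$ is comparable to $\mathcal N_{\rm in}^2$. The upper bound is immediate.

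The integrand of $\mathcal B$ is a bounded quadratic form in $(\varepsilon\partial_\xi c,\ \varepsilon\partial_\xi w,\ w)$, with the last entry measured in $H^1$. Take a partition of unity $\sum\chi_i^2=1$ on $\Sigma$, with patches of diameter $\delta_1$. Replacing $\mathcal B(c,w)$ by $\sum_i\mathcal B(\chi_ic,\chi_iw)$ costs at most
$$
C_{\delta_1}\,\varepsilon\big(\|c\|_{L^2(\Sigma)}+\mathcal N_{\rm in}\big)\mathcal N_{\rm in}. \tag{5.7}
$$

On each patch use (5.3), and freeze $\gamma$, $k$, $\zeta$, $Z$ and the volume density at the center. Remove the cutoff from $Z$, and project $\chi_iw$ off the frozen kernel. Since $\Pi w=0$ and $\Pi\,\partial w=-(\partial\Pi)w$, the total cost is $C(\delta+\delta_1)\mathcal N_{\rm in}^2$, plus another term of the form (5.7).

Choose linear coordinates on the patch in which $\gamma^{pq}=\delta^{pq}$ and $(k^p)=(\kappa_X,0,\dots,0)$, and rescale them by $\varepsilon$. The frozen form is then exactly (3.2) with $\kappa=\kappa_X$ along each line in the first direction, plus the squared derivatives in the other directions.

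Since $\kappa_X<\kappa_*(\zeta)$, we can apply (2.3), with a uniform constant. Summing over the patches gives
$$
\mathcal B\ge C^{-1}\!\int\big(\varepsilon^2|\partial_\xi c|^2+\varepsilon^2\|\partial_\xi w\|^2+\|w\|_{H^1}^2\big)-C(\delta+\delta_1)\mathcal N_{\rm in}^2-C_{\delta_1}\varepsilon\big(\|c\|_{L^2}+\mathcal N_{\rm in}\big)\mathcal N_{\rm in},
$$
with $C$ independent of $\delta$ and $\delta_1$. Also, $\Pi\,\partial_tw=-(\partial_t\Pi)w$ implies
$$
\|v_0\|^2\ge C^{-1}\big(|\partial_tc|^2+\|\partial_tw\|^2\big)-C\|w\|^2 .
$$
Choose $\delta$ and $\delta_1$ small, then $K$ large, and finally $\varepsilon$ small. Young's inequality yields
$$
C^{-1}\mathcal N_{\rm in}^2\le E_{\rm in}\le C\mathcal N_{\rm in}^2. \tag{5.8}
$$

### Step 5. The exterior

On the support of $v^{\rm out}=(1-\chi)v$ we have $U=U^{\rm out}+O(\varepsilon^\infty)$. Use as components the real and imaginary parts of $v_\phi/\phi_\infty$, the Cartesian components of $v_A$, and $v_\sigma$. Up to $O(\varepsilon^\infty)$, the operator (5.1) is then diagonal, with entries
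$$
-\varepsilon^2\Box+2\lambda_\phi,\qquad -\varepsilon^2\Box+1,\qquad -\nabla^\nu\nabla_\nu+\beta-\alpha .
$$
Let $E_{\rm out}$ be the sum of the usual positive Klein–Gordon energies of these components of $v^{\rm out}$. It is comparable to $[v^{\rm out}]_0^2$. Since $\nabla_\nu\nabla_\rho-\nabla_\rho\nabla_\nu=O(\varepsilon)$,
$$
|E_{\rm out}'|\le CE_{\rm out}+C\varepsilon^{-1}\|Pv^{\rm out}\|_0\,E_{\rm out}^{1/2}. \tag{5.9}
$$

Put $E=\varepsilon^mE_{\rm in}+E_{\rm out}$; the factor $\varepsilon^m$ converts $dz$ to $dx$. By (5.8),
$$
C^{-1}\varepsilon\,[v]_0\le E^{1/2}\le C\,[v]_0 .
$$

The commutator $P(\chi v)-\chi Pv$ is supported in $\delta/2\le|x|\le\delta$, and is bounded by $C\varepsilon(|v|+|\varepsilon\partial_{t,\xi,x}v|)$. In this region $v=v^{\rm out}+w+c\cdot Z$ and $Z=O(\varepsilon^\infty)$. So the $L^2$ norm of the commutator is at most $C\varepsilon E^{1/2}$.

Adding $\varepsilon^m$ times (5.6) to (5.9) gives
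$$
|E'|\le CE+C\varepsilon^{-1}\|Pv\|_0\,E^{1/2}.
$$
Gronwall's inequality proves Proposition 5.1 for $r=0$.

### Step 6. Higher derivatives

In Cartesian components, $P+\varepsilon^2\Box$ is of first order in $\varepsilon\partial$. Its coefficients are bounded together with all their $\varepsilon\partial$ derivatives. So the commutator of $P$ with $(\varepsilon\partial_{\rm space})^r$, applied to $v$, has $L^2$ norm at most $C[v]_{r-1}$. Apply the case $r=0$ to $(\varepsilon\partial_{\rm space})^rv$ and induct. Each step loses a factor $\varepsilon^{-2}$. ∎

## 6. Proof of Theorem 1

Parts 1 and 2 were proved in Section 4. We prove part 3.

**Admissible data exist.** For walls, take the data of $U$. For strings, change only the initial value of $A_0$, by a function $b$. The Gauss constraint becomes
$$
(-\varepsilon^2\Delta+|\phi|^2)\,b=-\mathcal E(U)_{A_0}.
$$
The set $\{|\phi|<\frac12\}$ lies in an $O(\varepsilon)$ tube about a smooth curve. So for a large fixed $C_1$, it fills at most half of any cube of side $C_1\varepsilon$. Poincaré's inequality on these cubes gives $-\varepsilon^2\Delta+|\phi|^2\ge C^{-1}$. By elliptic regularity and (4.6), there is a solution $b\in H^\infty$ with $\|b\|_{r+1}\le C\varepsilon^{N+1}\le\varepsilon^N$.

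**The gauge-fixed equation.** Take any data as in part 3. Put $v=u-U$ and $\psi=G_U^*v$. Reset $\partial_tA_0$ so that $\psi=0$ at $t=0$. We still have $[v]_r(0)\le C\varepsilon^N$. Now solve
$$
\mathcal E(U+v)+G_{U+v}\psi=0. \tag{6.1}
$$

This is a semilinear wave system $Pv=-\mathcal E(U)-\mathcal R(v)$. The term $\mathcal R$ is a sum of quadratic and cubic monomials in $(v,\varepsilon\partial v)$, whose coefficients are bounded with all their $\varepsilon\partial$ derivatives. Since $r>n/2$, the system has a smooth local solution, which continues as long as $[v]_r$ stays bounded.

The rescaled Sobolev inequality gives $\|\mathcal R(v)\|_r\le C\varepsilon^{-n/2}[v]_r^2$ while $[v]_r\le\varepsilon^{n/2}$. Let $M(t)=\sup_{[0,t]}[v]_r$. As long as $M\le\varepsilon^{n/2}$, Proposition 5.1 and (4.6) give
$$
M\le C\varepsilon^{-2r-2}\big(\varepsilon^N+\varepsilon^{-n/2}M^2\big).
$$
We have $N>4r+4+n/2$. By a continuity argument, the solution exists on $[0,T]$ and satisfies $M\le2C\varepsilon^{N-2r-2}$. In particular $\|v\|_{L^\infty}\le C\varepsilon^{-n/2}M=O(\varepsilon)$.

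**Removing the gauge term.** Apply $G_u^*$ to (6.1). By (2.1),
$$
(-\varepsilon^2\Box+|\phi|^2)\psi=0,
$$
where $\phi$ is now the first component of $u$. At $t=0$ we have $\psi=0$. The $A_0$ component of (6.1) and the Gauss constraint give $\partial_t\psi=0$ there as well. Hence $\psi\equiv0$, and $u$ solves (1.1).

Finally, an $O(\varepsilon^2)$ change of the worldsheet changes $x/\varepsilon$ and $\Theta/\varepsilon$ by $O(\varepsilon)$. This gives the last assertion of the theorem. ∎

## 7. Proof of Theorem 2

We use convexity in the squares of the fields, a classical device (see [BO]), and a Perron–Frobenius argument of the kind used in [GS, ABCP]. Put $M=\beta-\alpha+\zeta$. Then $\zeta\in\mathcal I_0$ means $0<M<\beta-e_0$.

### (a) Walls

**Existence.** For real $(f,s)$,
$$
V+\tfrac\zeta2s^2=\Big[\tfrac{\lambda_\phi}4(1-f^2)^2-\tfrac\beta2(1-f^2)s^2+\tfrac{\lambda_\sigma}4s^4\Big]+\tfrac M2s^2 .
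$$
Since $\beta^2<\lambda_\phi\lambda_\sigma$, the bracket is a positive definite quadratic form in $(1-f^2,s^2)$.

Minimize the energy on $(0,\infty)$ over $1-f,\,s\in H^1$ with $f(0)=0$. Taking absolute values and truncating, we may assume $0\le f\le1$ and $s\ge0$. The direct method gives a minimizer. It is unique among nonnegative pairs, because the energy is strictly convex in $(f^2,s^2)$. Extending $f$ oddly and $s$ evenly gives a smooth critical point.

If $s\equiv0$, then $f$ is the kink. The second variation in $s$ would then have the negative eigenvalue $e_0-\alpha+\zeta$, with an even eigenfunction, which contradicts minimality. So $s\not\equiv0$. Uniqueness for ODEs now gives $s>0$ everywhere and $f>0$ on $(0,\infty)$.

Decreasing rearrangement of $1-f$ and $s$ on $(0,\infty)$ does not increase the energy, by the Pólya–Szegő and Hardy–Littlewood inequalities. By uniqueness, $f'\ge0$ and $s'\le0$ there. The profile converges exponentially at infinity, where the Hessian of the potential is $\operatorname{diag}(2\lambda_\phi,M)$.

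**Nondegeneracy.** Since $s>0$, we have $L_-\ge0$ with kernel spanned by $s$. Next,
$$
L_+=\begin{pmatrix}L_f&0\\0&L_-\end{pmatrix}+2\begin{pmatrix}\lambda_\phi f^2&\beta fs\\ \beta fs&\lambda_\sigma s^2\end{pmatrix},\qquad L_f=-\partial_z^2+\lambda_\phi(f^2-1)+\beta s^2 .
$$
This operator preserves the parity classes (odd, even) and (even, odd).

On odd functions $L_f\ge0$, because $L_ff=0$ and $f>0$ on $(0,\infty)$. The second matrix is positive definite for $z\ne0$. So $L_+$ is strictly positive on the first class.

The second class contains the null vector $(f',s')$. Let $(p_1,p_2)$ be any ground state in this class. On the half-line the off-diagonal entry of $L_+$ is positive, so $(|p_1|,-|p_2|)$ is also a ground state. By the strong maximum principle and the coupling, neither component vanishes anywhere on $(0,\infty)$. This ground state is therefore not orthogonal to $(f',s')$, and the lowest eigenvalue is zero. It is simple, since otherwise some nonzero ground state would have $p_1(1)=0$.

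**Dependence on $\zeta$.** If $\zeta_j\to\zeta$, the corresponding minimizers form a minimizing sequence for $\zeta$. They converge weakly to its unique minimizer. Each nonnegative term of the energy must converge, so the convergence is strong in $H^1$.

Since $L_+$ is invertible on the first parity class, the implicit function theorem shows that the family is smooth. Its $\zeta$ derivatives solve equations for $L_+$ with Schwartz right sides. They are Schwartz by the weighted argument of Section 4.1. ∎

### (b) Strings

We use the following theorem of Gustafson and Sigal [GS, Theorem 1, in the gauge-fixed form proved there].

> For every $\lambda_\phi>0$, the gauge-fixed Hessian $L^{\rm vor}$ of the abelian Higgs energy at the degree-one vortex is nonnegative. Its kernel is spanned by the two translation modes, and it is bounded below by a positive constant on their orthogonal complement.

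**Existence.** Put $\tau=1/\lambda_\sigma$ and $s=\sqrt\tau\,S$. The profile equations become the vortex equations, with the extra term $\tau\beta S^2\phi$, together with
$$
-\Delta S+(\beta f^2-\alpha+\zeta+S^2)S=0. \tag{7.1}
$$
At $\tau=0$ take the vortex, and minimize
$$
\int\tfrac12|\partial S|^2+\tfrac12\big(M-\beta(1-f_0^2)\big)S^2+\tfrac14S^4
$$
over $H^1(\mathbb R^2)$. This functional is coercive, and its negative term is weakly continuous. Its infimum is negative for $\zeta\in\mathcal I_0$. So it has a positive minimizer $S_\zeta$. By strict convexity in $S^2$ this minimizer is unique, and hence radial. It is continuous in $\zeta$, as in (a).

Let $L_-^0=-\Delta+\beta f_0^2-\alpha+\zeta+S_\zeta^2$. It has the positive null vector $S_\zeta$, so $L^0_-\ge0$. The linearization of (7.1) in $S$ is $L_-^0+2S_\zeta^2$, which is strictly positive.

Consider $H^2$ perturbations with the symmetry (2.2). They are annihilated by $G_0^*$ and are orthogonal to the translation modes. On them, the linearization of the whole system at $\tau=0$ is triangular, with invertible diagonal blocks $L^{\rm vor}$ and $L_-^0+2S_\zeta^2$. The implicit function theorem gives solutions that are smooth in $(\zeta,\tau)$, for $\zeta\in\overline{\mathcal I}$ and small $\tau$.

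**Nondegeneracy.** The operator $L_-$ is a small perturbation of $L_-^0$, whose lowest eigenvalue $0$ is simple and isolated. Since $L_-S=0$, the function $S$ is the ground state of $L_-$. So $S>0$, $L_-\ge0$ and $\ker L_-=\mathbb Rs$.

In the original variables, the entries of $L_+$ coupling $\phi$ to $\sigma$ are $O(\sqrt\tau)$. So $L_+$ is a small perturbation of $L^{\rm vor}\oplus(L_-^0+2S_\zeta^2)$. It has exactly two eigenvalues near zero, counted with multiplicity, and the rest of its spectrum is positive. Both eigenvalues vanish, because $Z_1,Z_2\in\ker L_+$.

**Decay.** For $|z|>1$, the radial function $b=(1-a)/|z|$ and the function $1-f$ satisfy
$$
(-\Delta+|z|^{-2}+f^2)\,b=0,\qquad \big(-\Delta+\lambda_\phi f(1+f)\big)(1-f)=(b^2+\beta s^2)f .
$$
The functions $b$, $S$ and $1-f$ tend to zero at infinity. The potentials in these equations and in (7.1) have positive limits. Comparison and elliptic estimates give exponential decay of these functions and their $z$ derivatives. Derivatives in $\zeta$ are handled as in (a). So $\mathcal I$ is a regular branch.

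**The stable set.** For $\zeta\le0$, stability holds and $\mu'+2\zeta\mu''>0$ by (3.1). For $\zeta>0$, stability implies this inequality by Lemma 3.1(b).

For the converse, the min–max principle gives $\ell\ge e_1-\alpha+\zeta-o(1)$ as $\tau\to0$, uniformly on $\mathcal I$. If $4\alpha<3e_0+e_1$, then
$$
3\zeta<3(\alpha-e_0)<e_1-\alpha .
$$
So $4\zeta<\ell$ for small $\tau$. If $\zeta>0$ and $\mu'+2\zeta\mu''>0$, parts (c) and (a) of Lemma 3.1 give $\sqrt\zeta<\kappa_*(\zeta)$. ∎

## References

[ABCP] S. Alama, L. Bronsard, A. Contreras, D. Pelinovsky, *Domain walls in the coupled Gross–Pitaevskii equations*, Arch. Ration. Mech. Anal. 215 (2015), 579–610.

[BO] H. Brezis, L. Oswald, *Remarks on sublinear elliptic equations*, Nonlinear Anal. 10 (1986), 55–64.

[C] B. Carter, *Stability and characteristic propagation speeds in superconducting cosmic and other string models*, Phys. Lett. B 228 (1989), 466–470.

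[CJ] M. Czubak, R. L. Jerrard, *Topological defects in the abelian Higgs model*, Discrete Contin. Dyn. Syst. 35 (2015), 1933–1968.

[DS] R. L. Davis, E. P. S. Shellard, *Cosmic vortons*, Nuclear Phys. B 323 (1989), 209–224.

[dPJM] M. del Pino, R. L. Jerrard, M. Musso, *Interface dynamics in semilinear wave equations*, Comm. Math. Phys. 373 (2020), 971–1009.

[GJ] A. Geevechi, R. L. Jerrard, *Adiabatic approximation of Abelian Higgs models*, arXiv:2512.12525.

[GS] S. Gustafson, I. M. Sigal, *The stability of magnetic vortices*, Comm. Math. Phys. 212 (2000), 257–275.

[HKM] T. Hughes, T. Kato, J. Marsden, *Well-posed quasi-linear second-order hyperbolic systems with applications to nonlinear elastodynamics and general relativity*, Arch. Ration. Mech. Anal. 63 (1977), 273–294.

[J] R. L. Jerrard, *Defects in semilinear wave equations and timelike minimal surfaces in Minkowski space*, Anal. PDE 4 (2011), 285–340.

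[P] P. Peter, *Superconducting cosmic string: equation of state for spacelike and timelike current in the neutral limit*, Phys. Rev. D 45 (1992), 1091–1102.

[Sa] I. C. Salgado, *Approximate solutions to the superconducting interface model*, PhD thesis, University of Toronto, 2025.

[St] D. Stuart, *Dynamics of abelian Higgs vortices in the near Bogomolny regime*, Comm. Math. Phys. 159 (1994), 51–91.

[T] K. Thompson, *Equivariant solutions to a system of nonlinear wave equations with Ginzburg–Landau type potential*, arXiv:1601.02299.

[W] E. Witten, *Superconducting strings*, Nuclear Phys. B 249 (1985), 557–592.
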